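\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Mob}{\textup{M\"ob}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Ant}{\mathrm{Ant}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

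\title{Groups of sphere homeomorphisms that contain the rotations and non-maximality of the M\"obius group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the M\"obius group is not a maximal closed group of orientation-preserving homeomorphisms of $\bS^n$ for $n\geq 2$, and we disprove all three parts of the kernel subgroup conjecture of Kwakkel and Tal. Using Poisson brackets of spherical harmonics, we also show that their list of groups containing $\SO(3)$ is complete for groups generated by bi-Lipschitz maps, and for arbitrary groups if uniform convergence is replaced by pointwise convergence.
\end{abstract}

\section{Introduction}

Closed transitive groups of circle homeomorphisms are very rigid. Following a proposal of Ghys \cite{Gh01}, Giblin and Markovic \cite{GM06} classified those that contain a nonconstant path. In particular they proved de la Harpe's conjecture that $\mathrm{PSL}(2,\R)$ is a maximal closed group of orientation-preserving homeomorphisms. In higher dimensions, Le Roux \cite{LR14} proved that the volume-preserving group is maximal, but the question for the M\"obius group has remained open.

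Let $\Homeo$ be the group of orientation-preserving homeomorphisms of $\bS^2$, with the uniform topology. Let $\mu$ be the normalised area measure and $P(x)=-x$ the antipodal map. Seven closed subgroups are known to contain the rotations, and we call them \emph{standard}. Three are Lie groups:
\[
K=\SO(3),\qquad \Mob=\mathrm{PSL}(2,\C),\qquad \Lin=\SL(3,\R),
\]
where $\Lin$ acts on rays in $\R^3$. The others are $\Homeo$, the centraliser $\Ant$ of $P$, and their area-preserving subgroups $\Homeo_\mu$ and $\Ant_\mu$. We identify $\Ant$ with the homeomorphism group of $\RP^2$.

Kwakkel and Tal \cite[\S1.3]{KT13} asked whether this list is complete. Their \emph{kernel subgroup conjecture} consists of three assertions about closed subgroups $G\subseteq\Homeo$:
\begin{itemize}
\item[(1)] if $\Mob\subsetneq G$, then $G=\Homeo$;
\item[(2)] if $\Lin\subsetneq G\subseteq \Ant$, then $G=\Ant$;
\item[(3)] if $\Lin\subseteq G$ and $G\not\subseteq\Ant$, then $G=\Homeo$.
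\end{itemize}
They proved several maximality relations between standard groups, and transitivity on triples for groups of $C^1$-diffeomorphisms that contain $K$ and do not lie in $\Ant$. Towards (1), Lakatos and Tal \cite{LT21} showed that every proper extension of $\Mob$ by $C^1$-diffeomorphisms is $4$-transitive.

We approach the problem with an idea of Janssens and Wang \cite[\S2.2]{JW26}. To classify invariant bilinear forms on the Poisson algebra of $\bS^2$, they use that every spin occurs exactly once, and that the bracket with a quadratic harmonic raises the spin. Information about low spins then propagates to all spins. We use this ladder to propagate membership in a group. The vector fields to which it applies are extracted from nonsmooth maps by averaging over rotations.

\subsection{Main results and structure of the paper}

The first result says that the list is complete in two senses.

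\begin{TheoremA}
Let $\Gamma\subseteq\Homeo$ be a group that contains $K$.
\begin{itemize}
\item[a)] The uniform closure $\overline\Gamma$ has a largest standard subgroup, and this subgroup contains every bi-Lipschitz element of $\overline\Gamma$. In particular, $\overline\Gamma$ is standard if $\Gamma$ is generated by bi-Lipschitz maps.
\item[b)] For the topology of pointwise convergence, $\Gamma$ is a dense subgroup of one of the groups $K$, $\Mob$, $\Lin$, $\Ant$, $\Homeo$.
\end{itemize}
\end{TheoremA}

Part b) needs no regularity. It shows, for example, that every proper extension of $\Mob$ has only dense orbits on $r$-tuples of distinct points, for all $r$. The Lie algebraic part of the proof is in Section~\ref{sec:Lie}, and the averaging arguments are in Section~\ref{sec:avg}.

For smooth diffeomorphisms, maximality results go back to Lukatskii \cite{Lu77}, who also decomposed vector fields under the rotation group. Section~\ref{sec:Lie} overlaps with his work. The new content of Theorem A is the passage to nonsmooth maps.

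By Theorem A, a nonstandard group must contain very irregular maps, and no closed relation among finitely many points can distinguish it from all standard groups. Our main result is that such groups exist.

\begin{TheoremB}
All three parts of the kernel subgroup conjecture are false. There are infinitely many nonstandard closed groups $G$ of each of the following types:
\begin{itemize}
\item[a)] $\Mob\subsetneq G\subsetneq\Homeo$;
\item[b)] $\Lin\subsetneq G\subsetneq\Ant$;
\item[c)] $\Lin\subsetneq G\subsetneq\Homeo$ and $G\not\subseteq\Ant$;
\item[d)] $K\subsetneq G\subsetneq\Ant_\mu$.
\end{itemize}
Each of them is topologically generated by the indicated Lie group and one area-preserving homeomorphism, and has no bi-Lipschitz elements outside that Lie group.
\end{TheoremB}

We prove this in Section~\ref{sec:exotic}, by a topological construction that works in every dimension $n\geq 2$. The extra generator is a limit of multivalued maps, each of which can imitate the preceding one along words of arbitrary length. Section~\ref{sec:beyond} records the consequences in higher dimensions.

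\section{Lie algebras that contain $\mathfrak{so}(3)$}\label{sec:Lie}

Let $V_l$ be the space of real spherical harmonics of spin $l$. The Laplacian acts on it by $-\lambda_l$, where $\lambda_l=l(l+1)$. Let $J$ be the complex structure of $\bS^2$, and let $c=a+ib\in\C$ act on vector fields as $a+bJ$. We write $X_f=J\nabla f$ and $\{f,g\}=X_fg$, so that $[X_f,X_g]=X_{\{f,g\}}$.

By the Hodge decomposition, the Lie algebra of $K$-finite vector fields is
\[
\fv=\bigoplus_{l\geq1}(\nabla V_l\oplus J\nabla V_l).
\]
We denote the projection onto the $l$-th summand by $\Pi_l$. The Lie algebra of $K$ is $\fk=J\nabla V_1$. A subalgebra $\fg$ with $\fk\subseteq\fg\subseteq\fv$ is a $K$-submodule. Since the $V_l$ are absolutely irreducible, it has the form $\fg=\bigoplus_l W_l\nabla V_l$ for real subspaces $W_l\subseteq\C$.

\begin{Theorem}\label{thm:Lie}
There are exactly seven subalgebras $\fk\subseteq\fg\subseteq\fv$. They consist of the fields in $\fv$ whose flows lie in one of the standard groups:
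\[
\begin{array}{l|cccc}
 & W_1 & W_2 & W_l,\ l\geq3\text{ odd} & W_l,\ l\geq 4\text{ even}\\ \hline
K & i\R&0&0&0\\
\Mob&\C&0&0&0\\
\Lin&i\R&\R&0&0\\
\Ant_\mu&i\R&0&i\R&0\\
\Ant&i\R&\R&i\R&\R\\
\Homeo_\mu&i\R&i\R&i\R&i\R\\
\Homeo&\C&\C&\C&\C
\end{array}
\]
\end{Theorem}

\subsection{The spin ladder}

We write $\{V_k,V_l\}$ for the span of all brackets of elements of $V_k$ and $V_l$. The case $k=2$ of part b) below is the lemma used in \cite{JW26}.

\begin{Lemma}\label{lem:ladder}
Let $j,k,l\geq1$.
\begin{itemize}
\item[a)] The condition $V_j\subseteq\{V_k,V_l\}$ is symmetric in $j,k,l$.
\item[b)] We have $V_{k+l-1}\subseteq\{V_k,V_l\}$.
\item[c)] We have $V_1\subseteq\{V_l,V_l\}$, and $V_3\subseteq\{V_l,V_l\}$ if $l\geq2$.
\end{itemize}
\end{Lemma}
\begin{proof}
Each spin occurs once in $L^2(\bS^2)$, so the submodule $\{V_k,V_l\}$ contains $V_j$ unless it is orthogonal to $V_j$. Since $\int\{f,g\}h\,d\mu$ is alternating, a) follows.

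For the rest we complexify the functions and put $\zeta=x+\sqrt{-1}\,y$. Then $\{z,\zeta\}$ is a nonzero multiple of $\zeta$. The bracket of the harmonics $z\zeta^{k-1}$ and $\zeta^l$ is therefore a nonzero multiple of $\zeta^{k+l-1}$, which proves b). The first claim of c) follows from a) and b) with $k=1$. Finally, $5z^3-3z\in V_3$, and $\int\{5z^3-3z,\zeta^l\}\overline\zeta{}^{\,l}d\mu$ is a nonzero multiple of
\[
\int_{-1}^1(5z^2-1)(1-z^2)^l\,dz=\Big(\frac5{2l+3}-1\Big)\int_{-1}^1(1-z^2)^l\,dz.
\]
This does not vanish for $l\geq2$.
\end{proof}

\subsection{Gradient fields and the proof of Theorem~\ref{thm:Lie}}

\begin{Lemma}\label{lem:grad}
Let $\fk\subseteq\fg\subseteq\fv$ be a subalgebra.
\begin{itemize}
\item[a)] If $c\in W_l$, $|c|=1$ and $V_j\subseteq\{V_l,V_l\}$, then $i\big(1-(1+c^2)\lambda_l/\lambda_j\big)\in W_j$.
\item[b)] If $W_1=\C$, then $W_l\subseteq W_{l+1}$ for all $l\geq2$.
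\end{itemize}
\end{Lemma}
\begin{proof}
Let $f,g\in V_l$. The Hessian of $f$ is $\frac12\Delta f+S_f$, where the trace-free part $S_f$ anticommutes with $J$. Since $J$ is parallel,
\[
[c\nabla f,c\nabla g]=S_g\nabla f-S_f\nabla g+\tfrac12c^2\lambda_lY,\qquad Y=f\nabla g-g\nabla f.
\]
We have $\dv Y=0$ and $\dv JY=-2\{f,g\}$, so $Y=X_h$ with $\Delta h=2\{f,g\}$. Comparing with the case $c=i$ gives
\[
[c\nabla f,c\nabla g]=\sum_{j\geq1}\Big(1-(1+c^2)\frac{\lambda_l}{\lambda_j}\Big)J\nabla\{f,g\}_j,
\]
where $\{f,g\}_j$ is the component in $V_j$. This proves a).

For b), let $p(z)\in V_l$ be the Legendre polynomial. The field $\nabla z\in\fg$ is conformal, so its Lie derivative commutes with $J$. Hence
\[
[\nabla z,c\nabla p(z)]=c(1-z^2)p''(z)\nabla z=c\nabla q(z)
\]
for a polynomial $q$ of degree exactly $l+1$. Its component in $V_{l+1}$ is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
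The rows of the table describe the Killing, conformal and projective fields, and the fields subject to some of the conditions $\dv Y=0$ and $P_*Y=Y$. We show that there are no other subalgebras.

Put $I=\{l: i\in W_l\}$ and $D=\{l: W_l\not\subseteq i\R\}$, so that $1\in I$ and $\dv\fg=\bigoplus_{l\in D}V_l$. Note that $\dv[X_f,Y]=\{f,\dv Y\}$. For $k\in I$ and $l\geq1$, Lemma~\ref{lem:ladder} therefore gives
\[
l\in I\iff l+k-1\in I,\qquad l\in D\iff l+k-1\in D.
\]
It also shows that $3\in I$ unless $I=\{1\}$. So $I$ is $\{1\}$, the set of odd positive integers, or the set of all positive integers.

Suppose that $W_1=\C$. If all other $W_l$ vanish, we are in the row $\Mob$. Otherwise some unit number $c$ lies in $W_l$ for all large $l$, by Lemma~\ref{lem:grad}b). Then $W_3$ contains $i-i(1+c^2)\lambda_l/12$ for all large $l$, and hence contains $i$. Consequently $i\in W_4$. So $I$ contains all positive integers, and so does $D$ because $1\in D$. Thus $\fg=\fv$.

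Suppose that $W_1=i\R$. By Lemma~\ref{lem:grad}a) with $j=1$, every unit number in $W_l$ has a real square. So each $W_l$ is $0$, $\R$ or $i\R$, and $I\cap D=\emptyset$. If $I$ contains all positive integers, we obtain $\Homeo_\mu$. If $I$ consists of the odd ones, then $D$ is empty or consists of the even ones, and we obtain $\Ant_\mu$ or $\Ant$. If $I=\{1\}$ and $l\in D$, then $i(1-\lambda_l/6)\in W_3$, which forces $l=2$. This gives $K$ or $\Lin$.
\end{proof}

\subsection{The largest standard subgroup}

For a closed group $K\subseteq G\subseteq\Homeo$, let $\fg(G)$ be the set of $Y\in\fv$ whose flow $e^{tY}$ lies in $G$. The product formulas for the flows of a sum and of a bracket show that $\fg(G)$ is a subalgebra. Let $H(G)$ be the standard group in the corresponding row of the table.

\begin{Proposition}\label{prop:standard}
$H(G)$ is the largest standard subgroup of $G$.
\end{Proposition}
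\begin{proof}
It suffices to show that each standard group is topologically generated by the flows of its row. For the three connected Lie groups this is clear.

Each of the other rows is $C^\infty$-dense in the smooth fields with the same symmetries. So the closed group that it generates contains the endpoints of all smooth isotopies with these symmetries that start at the identity. The groups $\mathrm{Diff}_+(\bS^2)$ and $\mathrm{Diff}(\RP^2)$ are connected \cite{Sm59,EE69}, and so are their area-preserving subgroups \cite{Mo65}. Finally, every homeomorphism of a closed surface is a uniform limit of diffeomorphisms \cite{Mun60}, and these can be chosen to preserve area if the homeomorphism does \cite{Si07,Mul14}. (The correction of the Jacobian is local, and applies to the area density of $\RP^2$.)
\end{proof}

\begin{Lemma}\label{lem:normaliser}
Let $H$ be $K$, $\Mob$, $\Lin$ or $\Ant$. If $f\in\Homeo$ and $fKf^{-1}\subseteq H$, then $f\in H$.
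\end{Lemma}
\begin{proof}
A homeomorphism that commutes with $K$ sends $x$ to a fixed point of the stabiliser of $x$, so it equals $\id$ or $P$. For $H=\Ant$, this gives $f^{-1}Pf=P$.

In the other cases $K$ is a maximal compact subgroup of the connected Lie group $H$, so $fKf^{-1}$ is conjugate in $H$ to a subgroup of $K$. Injective continuous endomorphisms of $\SO(3)$ are inner. Hence $hf$ commutes with $K$ for some $h\in H$, and $hf=\id$ because $P$ reverses orientation.
\end{proof}

\section{Averaging over rotations}\label{sec:avg}

In this section we use the Euclidean distance of $\R^3$. For an integrable map $X\colon\bS^2\to\R^3$ and $\rho\in C^\infty(K)$, put
\[
k_*X(x)=kX(k^{-1}x),\qquad \rho*X=\int_K\rho(k)\,k_*X\,dk.
\]
Then $\|\rho*X\|_\infty\leq\|\rho\|_\infty\|X\|_1$. Let $\chi_l$ be the character of $V_l$, $l\geq1$. For small $s$ of either sign, $\rho_{l,s}=1+s(2l+1)\chi_l$ is a probability density on $K$. If $X$ is tangent to the sphere, then
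\begin{equation}\label{eq:projection}
\rho_{l,s}*X=s\,\Pi_lX.
\end{equation}

\subsection{Bi-Lipschitz maps}

Let $G\supseteq K$ be closed, let $f\in G$ be bi-Lipschitz, and let $R\in\fk$. By Rademacher's theorem, $X=f_*R$ is a bounded measurable vector field.

\begin{Proposition}\label{prop:Lipschitz}
We have $\Pi_lX\in\fg(G)$ for all $l$.
\end{Proposition}
\begin{proof}
Put $\rho=\rho_{l,s}$ and $Z=\rho*X$. By \eqref{eq:projection}, it suffices to show that $e^Z\in G$. Let $h_t=fe^{tR}f^{-1}\in G$ and $v_t=(h_t-\id)/t$. There is $\Lambda\geq2$ such that all $h_t$ are $\Lambda$-Lipschitz and $|v_t|\leq\Lambda$. Moreover, $v_t\to X$ almost everywhere as $t\to0$.

Fix $\eps>0$, and define $A$ by $e^{A\eps}=4\Lambda^4$. Choose a continuous field $Y$ with $|Y|\leq\Lambda$, so close to $X$ in $L^1$ that
\[
\|\rho*Y-Z\|_\infty\leq\eps,\qquad \|\rho\|_\infty\int\big(e^{A|v_t-Y|}-1\big)\,d\mu\leq1
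\]
for all small $t$. Let $k_1,k_2,\ldots$ be independent random rotations with density $\rho$. By the law of large numbers in $C(\bS^2,\R^3)$, there is $b$ such that
\begin{equation}\label{eq:block}
\Big\|\frac1b\sum_{j=1}^bk_{j*}Y-\rho*Y\Big\|_\infty
\end{equation}
has expectation at most $\eps$. Let $N$ be a large multiple of $b$, and put $t=1/N$. Define $g_0=\id$ and $g_j=k_jh_tk_j^{-1}g_{j-1}\in G$. The points $x_j=g_j(x)$ satisfy
\[
x_j=x_{j-1}+\tfrac1N\,k_{j*}v_t(x_{j-1}).
\]

Put $E(x)=\frac1N\sum_{j=1}^N|v_t-Y|(k_j^{-1}x_{j-1})$. Conditionally on $k_1,\ldots,k_{j-1}$, the point $k_j^{-1}x_{j-1}$ has density at most $\|\rho\|_\infty$. So $e^{ANE(x)}$ has expectation at most $2^N$, and
\[
\mathbb P\big(E(x)>\eps\big)\leq(2\Lambda^4)^{-N}.
\]
Take a $\Lambda^{-2N}$-dense set $\mathcal N\subset\bS^2$ with $O(\Lambda^{4N})$ points. With probability $1-O(2^{-N})$ we have $E\leq\eps$ on $\mathcal N$. With probability at least $\frac12$, the mean of the errors \eqref{eq:block} over the $N/b$ consecutive blocks of indices is at most $2\eps$. Fix rotations with both properties.

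Within a block, $x_j$ moves by at most $b\Lambda/N$, and the fields $k_*Y$ are equicontinuous. Replacing $v_t$ by $Y$, then the block averages by $\rho*Y$, and then $\rho*Y$ by $Z$, we obtain
\[
\Big|x_j-x-\frac1N\sum_{r<j}Z(x_r)\Big|\leq4\eps+o(1)
\]
as $N\to\infty$, uniformly in $j\leq N$ and $x\in\mathcal N$. Gronwall's inequality gives $|g_N-e^Z|\leq C\eps+o(1)$ on $\mathcal N$, where $C$ depends only on $Z$. Since $g_N$ is $\Lambda^N$-Lipschitz, the same estimate holds on $\bS^2$. As $G$ is closed, $e^Z\in G$.
\end{proof}

\begin{proof}[Proof of Theorem A, part a)]
Let $G=\overline\Gamma$, and let $f\in G$ be bi-Lipschitz. We must show that $f\in H(G)$.

If a bi-Lipschitz map $\psi$ and a smooth field $Y$ satisfy $\psi_*R=Y$ almost everywhere, then $\psi e^{tR}=e^{tY}\psi$. Indeed, by Fubini's theorem, $t\mapsto\psi(e^{tR}x)$ is a Lipschitz integral curve of $Y$ for almost every $x$.

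If $\fg(G)$ is finite dimensional, then $f_*\fk\subseteq\fg(G)$ by Proposition~\ref{prop:Lipschitz}. So $fKf^{-1}\subseteq H(G)$, and Lemma~\ref{lem:normaliser} applies.

If $\fg(G)$ consists of $P$-invariant fields, then $P_*f_*R=f_*R$ for all $R\in\fk$. So $f^{-1}Pf$ commutes with $K$, and $f\in\Ant$.

If $\fg(G)$ consists of divergence-free fields, then
\[
0=\int (f_*R)u\,d\mu=\int R(u\circ f)\,\det Df\,d\mu
\]
for all smooth functions $u$, and by approximation for all Lipschitz $u$. We may therefore take $u\circ f$ to be any smooth function. So $\det Df$ is $K$-invariant, and $f$ preserves area.

These three statements give $f\in H(G)$ in every row of the table.
\end{proof}

\begin{Remark}
A closed group $G\supseteq\Mob$ equals $\Homeo$ as soon as one of its elements has an invertible, nonconformal derivative at one point. Indeed, rescaling at that point shows that $G$ contains a nonconformal $\R$-linear map of $\C$, which is bi-Lipschitz on the sphere. In particular, this holds if $G$ contains a quasiconformal map that is not M\"obius.
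\end{Remark}

\subsection{Pointwise convergence}

Call a closed $\Gamma$-invariant subset of some power $(\bS^2)^r$ an \emph{invariant}. In this subsection, $G$ is the group of all elements of $\Homeo$ that map every invariant onto itself. It is uniformly closed. Since orbit closures are invariants, $f$ lies in $G$ if and only if $f$ and $f^{-1}$ lie in the pointwise closure of $\Gamma$. So $\Gamma$ is pointwise dense in $G$, and it remains to identify $G$.

Let $\Omega_r$ be the set of $r$-tuples with $x_i\neq\pm x_j$ for $i\neq j$. It is connected, and $\Ant_\mu$ acts transitively on it. Part b) of Theorem A follows from the next two lemmas.

\begin{Lemma}
If, for all $r$, every invariant that meets $\Omega_r$ contains $\Omega_r$, then $G=\Ant$ or $G=\Homeo$.
\end{Lemma}
\begin{proof}
Every finite set lies in $\{\pm x_1,\ldots,\pm x_r\}$ for some tuple in $\Omega_r$. If $G\subseteq\Ant$, the hypothesis therefore shows that $\Gamma$ is pointwise dense in $\Ant$, and $G=\Ant$.

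If $f\in G\setminus\Ant$, then $fKf^{-1}\not\subseteq\Ant$ by Lemma~\ref{lem:normaliser}. Since $K$ is connected, $G\setminus\Ant$ has elements arbitrarily close to the identity. After conjugation by a rotation, such an element destroys a given antipodal pair in a tuple, and it creates no new ones. So $G$ moves every tuple of distinct points into $\Omega_r$. It follows that every such tuple has a dense $\Gamma$-orbit, and $G=\Homeo$.
\end{proof}

\begin{Lemma}
If some invariant $\cO_0$ meets $\Omega_r$ without containing it, then $G$ is $K$, $\Mob$ or $\Lin$.
\end{Lemma}
\begin{proof}
We have $\Ant_\mu\not\subseteq G$, so $H=H(G)$ is one of the three Lie groups. Write $\fg=\fg(G)$, and suppose that $G\neq H$. By Lemma~\ref{lem:normaliser} there are $h_n\in G\setminus H$ with $h_n\to\id$.

Consider the $L^2$-projection of $e^Yh-\id$ onto $\fg$, as a function of $Y\in\fg$. Its derivative at $(Y,h)=(0,\id)$ is the identity. By the implicit function theorem, we may multiply the $h_n$ by small elements of $H$ so that $v_n=h_n-\id$ is orthogonal to $\fg$ in $L^2(\bS^2,\R^3)$. After passing to a subsequence, $u_n=v_n/\|v_n\|_2$ has a weak limit $u\perp\fg$. Since $\langle v_n(x),x\rangle=-\frac12|v_n(x)|^2$, the radial parts of the $u_n$ tend to zero in norm, and $u$ is tangent to the sphere.

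\emph{The weak limit vanishes.} A \emph{normal} to an invariant $\cO$ at $(x_i)\in\cO$ is a tuple of vectors $\xi_i\in T_{x_i}\bS^2$ such that, for some $C$,
\[
\textstyle\sum_i\langle\xi_i,y_i-x_i\rangle\leq C\sum_i|y_i-x_i|^2\qquad\text{for all }(y_i)\in\cO.
\]
Given a normal, define bounded operators $T_i\colon L^2(\bS^2,\R^3)\to L^2(K)$ by $T_iv(k)=\langle\xi_i,k_*v(x_i)\rangle$. Taking $y_i=kh_nk^{-1}x_i$ gives
\begin{equation}\label{eq:normal}
\textstyle\sum_iT_iu_n(k)\leq C\|v_n\|_\infty\sum_i|u_n(k^{-1}x_i)|,
\end{equation}
and the right hand side tends to zero in $L^2(K)$. Integrate against $\rho_{l,s}$ for both signs of $s$, and let $n\to\infty$. By \eqref{eq:projection}, we find $\sum_i\langle\xi_i,\Pi_lu(x_i)\rangle=0$.

Bony's theorem \cite[Thm.~2.1]{Bon69} states that a Lipschitz vector field which is orthogonal to all normals of a closed set has a flow that preserves this set. So $\Pi_lu\in\fg$ for all $l$. Since $u\perp\fg$, we get $u=0$.

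\emph{This is impossible.} Choose a tuple outside $\cO_0$ that is close to a boundary point of $\cO_0$ in $\Omega_r$, and let $(x_i)\in\Omega_r$ be a nearest point of $\cO_0$. The tangential part of their difference is a nonzero normal, say with $\xi_1\neq0$. Let $r_\theta$ be the rotation about $x_1$ through the angle $\theta$. The operator
\[
\mathcal AF(k)=\frac1{2\pi}\int_0^{2\pi}(1+\cos\theta)F(r_\theta k)\,d\theta
\]
on $L^2(K)$ preserves positivity, and $\mathcal AT_1=\frac12T_1$.

For $i\neq1$, the operator $\mathcal AT_i$ is compact. Indeed, for the action by left translation, $T_i$ takes values in the weights $\pm1$ about the axis $x_i$, whereas $\mathcal A$ is a combination of the projections onto the weights $0,\pm1$ about $x_1$. On the $l$-th Peter--Weyl block, a product of two such weight projections has norm $|d^l_{mm'}(\vartheta)|$, where $d^l_{mm'}$ is a Wigner function and $\vartheta\in(0,\pi)$ is the angle between $x_1$ and $x_i$. This norm is $O(l^{-1/2})$ by Darboux's asymptotics for Jacobi polynomials \cite[Thm.~8.21.8]{Sz75}.

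Hence $\mathcal AT_iu_n\to0$ in norm for $i\neq1$. Applying $\mathcal A$ to \eqref{eq:normal}, we see that the positive part of $T_1u_n$ tends to zero in norm. So does the negative part, because $T_1u_n(r_\pi k)=-T_1u_n(k)$. But the tangential parts of the $u_n$ have norms tending to $1$, so $\|T_1u_n\|_2^2\to\frac12|\xi_1|^2\neq0$.
\end{proof}

\section{Nonstandard groups}\label{sec:exotic}

Let $M$ be $\bS^n$ or $\RP^n$ with $n\geq2$. We write $d$ for the round distance and for the uniform distance between maps, and we use the maximum metric on $M\times M$. Let $L$ be the transformation group of $M$ induced by $\SO(n+1)$ or $\SL(n+1,\R)$, or the orientation-preserving M\"obius group if $M=\bS^n$. Then $L$ is closed and locally compact for the uniform topology. Its compact subsets are uniformly bi-Lipschitz, and its nontrivial elements have nowhere dense fixed point sets.

Call a diffeomorphism \emph{conservative} if it preserves volume and is isotopic to the identity.

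\begin{Theorem}\label{thm:exotic}
Let $\Phi$ be a finite set of homeomorphisms of $M$ that do not belong to $L$. Let $B\subset M$ be an open ball of radius $1/10$, and let $\eps>0$. There is a homeomorphism $f$, which is a uniform limit of conservative diffeomorphisms, such that:
\begin{itemize}
\item[a)] the closure of the group $\langle L,f\rangle$ is disjoint from $\Phi$;
\item[b)] the graph of $f$ is within Hausdorff distance $\eps$ of the union of $B\times B$ and the diagonal.
\end{itemize}
\end{Theorem}

As in the work of Oxtoby and Ulam \cite{OU41}, all perturbations are made by moving finitely many points. We use the following fact \cite{Boo69}: in a connected open set $U\subseteq M$, any finite tuple of distinct points can be sent to any other of the same length by a conservative diffeomorphism with compact support in $U$.

\subsection{Words and cell systems}

A \emph{word} of length $N\geq0$ is a formal expression
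\[
w=m_Nt^{s_N}m_{N-1}\cdots m_1t^{s_1}m_0,\qquad m_j\in L,\quad s_j=\pm1.
\]
It need not be reduced. Substituting a homeomorphism $f$ for $t$ gives a homeomorphism $w(f)$.

We also substitute relations $F\subseteq M\times M$, writing $F^{-1}$ for the transpose. An \emph{$F$-chain} for $w$ is a sequence $x_0,\ldots,x_N$ with
\[
(m_{j-1}x_{j-1},x_j)\in F^{s_j}\qquad(1\leq j\leq N).
\]
It \emph{leads from $x_0$ to $m_Nx_N$}. We say that $F$ \emph{$\delta$-avoids} $\Phi$ if, for each $\phi\in\Phi$, every word has an $F$-chain that leads from some $x$ to some $y$ with $d(y,\phi(x))>\delta$.

A \emph{cell system} $(f,\cC)$ consists of a conservative diffeomorphism $f$ and a finite family $\cC$ of disjoint, nonempty, connected open sets with dense union. Its \emph{relation} is the open set
\[
F=\bigcup_{Q\in\cC}Q\times f(Q),
\]
and its \emph{mesh} is the largest diameter of the sets $Q$ and $f(Q)$. For every word, the actual trajectory of a point under $w(f)$ is an $F$-chain for an open dense set of starting points.

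\begin{Proposition}\label{prop:refine}
Let $0<\delta'<\delta\leq1/10$ and $\eps>0$. Let $(f,\cC)$ be a cell system whose relation $F$ $\delta$-avoids $\Phi$. Then there is a cell system $(f',\cC')$ of mesh at most $\eps$ whose relation $F'$ $\delta'$-avoids $\Phi$. It can be chosen so that $F'$ is within Hausdorff distance $\eps$ of $F$, and
\[
d(f',f),\ d(f'^{-1},f^{-1})\leq\operatorname{mesh}(f,\cC)+\eps.
\]
\end{Proposition}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}, given Proposition~\ref{prop:refine}]
Let $f_0=\id$. Let $\cC_0$ consist of $B$ and the open $n$-simplices of a triangulation of $M\setminus B$ with diameters less than $\eps/2$. Choose $0<\delta\leq1/10$ smaller than the distance from $\Phi$ to $L$. Since $w(\id)\in L$ for every word, the relation $F_0$ $\delta$-avoids $\Phi$.

Apply the proposition repeatedly, with tolerances $2^{-j-1}\eps$ for $j\geq1$ and with constants $\delta_j$ that decrease to $\delta/2$. The resulting $f_j$ and their inverses converge uniformly, so $f=\lim f_j$ is a homeomorphism. The relations $F_j$ converge to the graph of $f$ in the Hausdorff metric, which gives b).

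Fix $w$ and $\phi\in\Phi$. For each $j$, take an $F_j$-chain from $x$ to $y$ with $d(y,\phi(x))>\delta/2$. A subsequence of these chains converges to a trajectory of $w(f)$. So $d(w(f),\phi)\geq\delta/2$ for every word $w$, which gives a).
\end{proof}

\subsection{Large elements of $L$}

This subsection deals with the noncompactness of $L$. Call a homeomorphism $\psi$ \emph{$\gamma$-collapsing} if there is a point $q\in M$ such that, for every $p\in M$, there are
\begin{equation}\label{eq:collapse}
z\in B(p,\gamma)\quad\text{and}\quad z'\in B(q,\gamma)\quad\text{with}\quad d(\psi z,\psi z')<\gamma.
\end{equation}

\begin{Lemma}\label{lem:collapse}
Let $\alpha,\alpha'$ be homeomorphisms of $M$, and let $\gamma>0$. Then $\alpha m\alpha'$ is $\gamma$-collapsing for all $m$ outside a compact subset of $L$.
\end{Lemma}
\begin{proof}
Let $m_j\to\infty$ in $L$. We claim that a subsequence converges pointwise on a dense set to a map $\pi$ whose nonempty fibres all accumulate at one point $q$. For the M\"obius group, a subsequence converges to a constant off one point. For $\SL(n+1,\R)$, we may assume that $m_j/\|m_j\|$ tends to a nonzero singular matrix $T$. Then $\pi$ is the map induced by $T$ off $\ker T$. Any unit vector $q\in\ker T$ will do, since $T(q+sx)=sTx$ for small $s>0$.

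The sequence $\alpha m_j\alpha'$ inherits this property. Take a finite $\gamma/2$-dense set of points $z$ in the domain of its limit. For each of them, take $z'$ in the same fibre and within $\gamma/2$ of the accumulation point. These pairs satisfy \eqref{eq:collapse} for large $j$. So no divergent sequence consists of exceptions to the lemma.
\end{proof}

Fix $\gamma>0$ and an open, relatively compact set $L_0\subseteq L$. We call a pair $(\beta_+,\beta_-)$ of conservative diffeomorphisms \emph{tame} if, with $\beta_0=\id$, all maps
\begin{equation}\label{eq:tame}
\beta_s\,m^{-1}\beta_{s'}^{-1},\qquad m\in L\setminus L_0,\quad s,s'\in\{+,-,0\},
\end{equation}
are $\gamma$-collapsing. The next lemma moves points without enlarging $L_0$.

\begin{Lemma}\label{lem:move}
There are constants $C_0,R_0>0$, depending only on $M$, with the following property. Let $(\beta_+,\beta_-)$ be tame, let $R<R_0$, and let $Z$ be a finite union of disjoint closed balls of radius less than $R$. Let $x_1,\ldots,x_k,y_1,\ldots,y_k$ be distinct points outside $Z$ with $d(x_i,y_i)<R$. Then there is a conservative $\theta$ such that
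\[
\theta(x_i)=y_i,\qquad\theta|_Z=\id,\qquad d(\theta,\id)\leq C_0R,
\]
and $(\theta\beta_+,\beta_-)$ is tame. The same holds with the roles of $+$ and $-$ exchanged.
\end{Lemma}
\begin{proof}
Let $\ell$ be a geodesic segment of length less than $\gamma/4$. We first show that $(\theta\beta_+,\beta_-)$ is tame for every conservative $\theta$ that is supported in a sufficiently thin neighbourhood of $\ell$. We may assume that $d(\theta,\id)<\gamma/3$. Each map $\psi$ in \eqref{eq:tame} is replaced by $\theta_1\psi\theta_2^{-1}$, where $\theta_1,\theta_2\in\{\theta,\id\}$.

By Lemma~\ref{lem:collapse}, there is a compact set $L_1$, independent of $\theta$, such that $\psi$ is $\gamma/3$-collapsing for $m\notin L_1$. In that case $\theta_1\psi\theta_2^{-1}$ is $\gamma$-collapsing.

The maps $\psi$ with $m\in L_1\setminus L_0$ form a compact set. Fix one of them, together with its point $q$. Since \eqref{eq:collapse} is an open condition, finitely many pairs $(z,z')$ serve for all $p$, and we can choose them so that $z,z',\psi z,\psi z'$ lie outside $\ell$. The same pairs serve for all nearby $\psi$. By compactness, there is a neighbourhood of $\ell$ that all these points avoid, for all $\psi$ in our set. A map $\theta$ supported there does not affect \eqref{eq:collapse}. This proves the claim.

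Now take the balls of radius $2R$ centred at a maximal $R$-separated set. They split into a bounded number of classes of pairwise disjoint balls, with a bound depending only on $M$. Assign each pair $x_i,y_i$ to a ball that contains both points. For small $R_0$, such a ball remains connected after removing $Z$ and finitely many points.

Treat the classes one after another, and the points one at a time. Join $x_i$ to $y_i$ inside its ball by a polygonal path that avoids $Z$ and the other given points, with segments shorter than $\gamma/4$. Move the point along each segment by a conservative diffeomorphism whose support lies in the ball, avoids $Z$ and the other points, and is thin enough to preserve tameness. Each class contributes at most $4R$ to the displacement of the composition.
\end{proof}

\subsection{Interlocking cells}

Consider a finite set of \emph{ports}. Each port $a$ has a sign $s(a)=\pm$, a centre $c_a\in M$, and a nonempty open set $Y_a\subseteq B(c_a,\sigma)$. Distinct ports of the same sign are called \emph{rivals}, and we assume that rivals have disjoint sets $Y_a$.

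\begin{Lemma}\label{lem:interlock}
There are $C,\sigma_0>0$, depending only on $M$, with the following property. Let $\sigma<\sigma_0$ and $\eta>0$, and suppose that $(\id,\id)$ is tame. Then there is a tame pair with $d(\beta_\pm,\id)\leq C\sigma$ such that the sets $X_a=\beta_{s(a)}^{-1}(Y_a)$ satisfy:
\begin{itemize}
\item[a)] Every point of $B(c_a,\sigma)$ is within distance $\eta$ of $X_a$.
\item[b)] Let $m\in\overline{L_0}$, and suppose that $m\overline B(c_a,\sigma)$ meets $\overline B(c_b,\sigma)$. If $a$ and $b$ are rivals, suppose also that $d(m,\id)\geq\sigma$. Then $mX_a$ meets $X_b$.
\end{itemize}
\end{Lemma}
\begin{proof}
The triples $(m,a,b)$ that satisfy the hypotheses of b) form a compact set $\mathcal T$. Let $\Lambda$ be a bi-Lipschitz constant for $\overline{L_0}$.

\emph{Marked points.} For each triple, the open set $B(c_a,2\sigma)\cap m^{-1}B(c_b,2\sigma)$ is nonempty. For rivals, it contains a point that $m$ does not fix. By compactness, there are $\kappa>0$ and pairwise disjoint finite sets $S_a^0\subset B(c_a,2\sigma)$ such that each triple admits $x\in S_a^0$ with
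\[
d(mx,c_b)<2\sigma-\kappa,\qquad\text{and}\qquad d(mx,x)>\kappa\ \text{ if $a,b$ are rivals}.
\]
We enlarge $S_a^0$ so that every point of $B(c_a,\sigma)$ is within $\eta$ of it.

Enumerate $\bigcup_aS_a^0$ as $x_1,\ldots,x_T$, and give $x_\nu$ a twin $x'_\nu$ at distance $\lambda^\nu$. Let $S_a$ consist of the points of $S_a^0$ and their twins, and put $S=\bigcup_aS_a$. Choose $\lambda<\kappa/\Lambda$ so small that the $S_a$ are disjoint subsets of the balls $B(c_a,2\sigma)$, and that $\{x_\nu,x'_\nu\}$ is the only pair in $S$ whose distance is within a factor $\Lambda$ of $\lambda^\nu$.

Consider a triple and its point $x_\nu$. Either one of $mx_\nu,mx'_\nu$ lies outside $S$, or $m$ preserves the pair $\{x_\nu,x'_\nu\}$. In the second case $mx_\nu\in S_a$, and $a$ is not a rival of $b$. In both cases, some point of $S_a$ is mapped into $B(c_b,2\sigma)$ and outside $S_{b'}$ for every rival $b'$ of $b$. By compactness, there is $r>0$ such that every triple admits $x\in S_a$ with
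\begin{equation}\label{eq:marked}
B(mx,r)\subseteq B(c_b,2\sigma),\qquad d(mx,S_{b'})>2r\ \text{ for all rivals $b'$ of $b$}.
\end{equation}

\emph{First move.} Apply Lemma~\ref{lem:move} with $R=3\sigma$, once for each sign. This gives a tame pair $(\alpha_+,\alpha_-)$ with $\alpha_{s(a)}(S_a)\subset Y_a$.

For $x\in S_a$, choose a closed ball $Z_x\subset Y_a$ centred at $\alpha_{s(a)}(x)$, and put $N_x=\alpha_{s(a)}^{-1}(Z_x)$. We take these balls so small that those of the same sign are disjoint, and that $N_x\subseteq B(x,r)$. Choose $0<r'<r$ with $B(x,\Lambda r')\subseteq N_x$ for all $x\in S$. Let $Z_\pm$ and $N_\pm$ be the unions of the $Z_x$ and $N_x$ of the given sign.

\emph{Second move.} Choose pairwise disjoint finite sets $S'_b$ such that $S'_b$ is an $r'/2$-dense subset of $B(c_b,2\sigma)\setminus N_{s(b)}$. Apply Lemma~\ref{lem:move} with $R=3(C_0+1)\sigma$ and $Z=Z_\pm$ to move each set $\alpha_{s(b)}(S'_b)$ into $Y_b$. We obtain a tame pair $(\beta_+,\beta_-)$ with displacement at most $C\sigma$, for which
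\[
X_b\supseteq S'_b\cup\bigcup_{x\in S_b}N_x.
\]

This gives a). For b), take $x$ as in \eqref{eq:marked}. The ball $B(mx,r')$ lies in $mN_x\subseteq mX_a$, and it misses the sets $N_{x'}$ that belong to rivals of $b$. If it meets $N_{x'}$ for some $x'\in S_b$, it meets $X_b$. Otherwise it lies in $B(c_b,2\sigma)\setminus N_{s(b)}$, and so it contains a point of $S'_b\subseteq X_b$.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:refine}}

\paragraph{The new cell system}
Take $\sigma<\sigma_0$ so small that $\{m\in L: d(m,\id)\leq\sigma\}$ is compact, and that
\begin{equation}\label{eq:sigma}
d(x,x')\leq\sigma\quad\Longrightarrow\quad\sigma+d(\phi x,\phi x')\leq\delta-\delta'\qquad(\phi\in\Phi).
\end{equation}
Choose a finite $\sigma/2$-dense subset of $F$ with distinct first coordinates and distinct second coordinates. Moving points inside each cell, we find a conservative $h$ that preserves all cells, such that the graph of $g=fh$ contains this subset.

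Enlarge the set of first coordinates to a finite set $\mathcal D\subset\bigcup\cC$, so dense that its open Voronoi cells $Y_p$ and their images $g(Y_p)$ have diameter less than $\sigma$. The $Y_p$ are connected and have dense union. All pairs $(p,g(p))$ with $p\in\mathcal D$ lie in $F$.

Each $p\in\mathcal D$ gives two ports. The port $(p,+)$ has centre $p$ and open set $Y_p$, and the port $(p,-)$ has centre $g(p)$ and open set $g(Y_p)$. Write $\bar a$ for the port opposite to $a$. By construction,
\begin{equation}\label{eq:dense}
F^{s}\subseteq\bigcup_{s(a)=s}B(c_a,\sigma)\times B(c_{\bar a},\sigma)\qquad(s=\pm).
\end{equation}

Choose $0<\gamma\leq\delta'$ smaller than the distance between any two disjoint sets among the $\overline{Y_a}$, and such that each $\phi\in\Phi$ maps $\gamma$-close points to $\delta'$-close points. By Lemma~\ref{lem:collapse}, we can choose $L_0$ so that $(\id,\id)$ is tame and $L_0$ contains all $m$ with $d(m,\id)\leq\sigma$. Let $\Lambda$ be a bi-Lipschitz constant for $\overline{L_0}$, and apply Lemma~\ref{lem:interlock} with $\eta=\sigma/\Lambda$. Define
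\[
f'=\beta_-^{-1}g\beta_+,\qquad\cC'=\{X_a: s(a)=+\}.
\]
This is a cell system, and its relation satisfies
\[
F'^{\,s}=\bigcup_{s(a)=s}X_a\times X_{\bar a}\qquad(s=\pm).
\]

Since $X_a\subseteq B(c_a,(C+1)\sigma)$, the new mesh and the Hausdorff distance between $F$ and $F'$ are $O(\sigma)$. The maps $g^{\pm1}$ are within $\operatorname{mesh}(f,\cC)$ of $f^{\pm1}$. By uniform continuity of $f^{\pm1}$, all the metric estimates in the proposition hold if $\sigma$ is small enough.

It remains to show that $F'$ $\delta'$-avoids $\Phi$. Suppose not. Then there are $\phi\in\Phi$ and a word $w$ such that
\begin{equation}\label{eq:dagger}
d(y,\phi x)\leq\delta'\quad\text{whenever an $F'$-chain for $w$ leads from $x$ to $y$}.
\end{equation}
Take such a word of minimal length $N$. Chains for words of length zero do not depend on the relation, so $N\geq1$.

\paragraph{There are no near cancellations}
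Suppose that $s_{j+1}=-s_j$ and $d(m_j,\id)<\sigma$ for some $0<j<N$. By Lemma~\ref{lem:interlock}b), $m_jX_a$ meets $X_a$ for every port $a$. So the subword $t^{-s_j}m_jt^{s_j}$ has an $F'$-chain from $z$ to $z$ for every $z$ in the open dense set $U=\bigcup_{s(a)=s_j}X_a$.

Delete this subword and multiply its two neighbouring letters, to obtain a shorter word $w'$. The $F'$-chains for $w'$ form an open set. Those with $m_{j-1}x_{j-1}\in U$ are dense in it, and they extend to chains for $w$ with the same endpoints. So $w'$ satisfies \eqref{eq:dagger}, contrary to minimality. We conclude that
\begin{equation}\label{eq:reduced}
s_{j+1}=-s_j\quad\Longrightarrow\quad d(m_j,\id)\geq\sigma.
\end{equation}

\paragraph{There are no large letters}
For $0\leq j\leq N$, put $u_j=m_Nf'^{\,s_N}\cdots f'^{\,s_{j+1}}m_j$. We claim that
\begin{equation}\label{eq:small}
\operatorname{diam}u_j(X_a)\leq2\delta'\qquad\text{if $j\geq1$ and $s(a)=-s_j$}.
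\end{equation}
For generic $z,z'\in X_a$, the trajectory of $w(f')$ with $x_j=z$ is an $F'$-chain. We obtain a second chain with the same starting point if we replace $x_j$ by $z'$ and follow the trajectory of $z'$ from there. These chains lead to $u_j(z)$ and $u_j(z')$, so \eqref{eq:small} follows from \eqref{eq:dagger} and continuity.

Fix $j$. Put $s=-s_j$ and $s'=s_{j+1}$, with the convention $s_0=s_{N+1}=0$, and define
\[
A=u_j\beta_s^{-1},\qquad A'=u_jm_j^{-1}\beta_{s'}^{-1}.
\]
Both maps send points at distance less than $\gamma$ to points at distance at most $4\delta'$. For $A$ and $j\geq1$, this follows from \eqref{eq:small}, because two such points lie in intersecting sets $\overline{Y_a},\overline{Y_b}$ of sign $s$. For $A'$ and $j<N$ the argument is the same, since $A'(Y_a)=u_{j+1}(X_{\bar a})$ when $s(a)=s'$. If $j=0$, then $A=w(f')$ is $\delta'$-close to $\phi$. If $j=N$, then $A'=\id$.

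Suppose that $m_j\notin L_0$. Then $A'=A\psi$, where $\psi=\beta_sm_j^{-1}\beta_{s'}^{-1}$ is $\gamma$-collapsing by tameness. With $q,z,z'$ as in \eqref{eq:collapse}, every $p\in M$ satisfies
\[
d(A'p,A'q)\leq d(A'p,A'z)+d(A\psi z,A\psi z')+d(A'z',A'q)\leq12\delta'<\pi/2.
\]
This is impossible, because $A'$ is surjective. So all letters $m_j$ lie in $L_0$.

\paragraph{Every old chain is imitated}
Let $x_0,\ldots,x_N$ be any $F$-chain for $w$. By \eqref{eq:dense}, there are ports $a_j$ of sign $s_j$ with
\[
m_{j-1}x_{j-1}\in B(c_{a_j},\sigma),\qquad x_j\in B(c_{\bar a_j},\sigma).
\]
Let $0<j<N$. If $\bar a_j$ and $a_{j+1}$ are rivals, then $s_{j+1}=-s_j$, so \eqref{eq:reduced} applies. In all cases, Lemma~\ref{lem:interlock}b) therefore gives a point
\[
x'_j\in X_{\bar a_j}\quad\text{with}\quad m_jx'_j\in X_{a_{j+1}}.
\]
By Lemma~\ref{lem:interlock}a), there are also points $x'_0\in m_0^{-1}X_{a_1}$ and $x'_N\in X_{\bar a_N}$ with $d(x_0,x'_0)\leq\sigma$ and $d(m_Nx_N,m_Nx'_N)\leq\sigma$.

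Then $x'_0,\ldots,x'_N$ is an $F'$-chain for $w$. From \eqref{eq:dagger} and \eqref{eq:sigma} we get $d(m_Nx_N,\phi x_0)\leq\delta$. Since the $F$-chain was arbitrary, this contradicts the assumption that $F$ $\delta$-avoids $\Phi$. This proves Proposition~\ref{prop:refine}, and with it Theorem~\ref{thm:exotic}. \qed

\subsection{The proof of Theorem B}\label{sec:proofB}

Let $f$ be as in Theorem~\ref{thm:exotic}, with $\eps$ small. It moves some point near $B$ by at least $1/10$, and it is $2\eps$-close to the identity outside the $\eps$-neighbourhood of $B$. A sequence in $L$ that tends to the identity on a nonempty open set tends to the identity in $L$. So $f\notin L$ if $\eps$ is small enough. If $M$ is a sphere, the same two properties show that $f$ does not commute with $P$.

Choose a nontrivial $\phi\in\Ant_\mu$ that is the identity on a nonempty open set. It belongs to none of the three Lie groups. Apply Theorem~\ref{thm:exotic} with $\Phi=\{\phi\}$ to
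\[
(M,L)=(\bS^2,\Mob),\quad(\RP^2,\Lin),\quad(\bS^2,\Lin),\quad(\RP^2,K),
\]
and let $G=\overline{\langle L,f\rangle}$, lifted to $\Ant$ when $M=\RP^2$. This gives groups of types a)--d), in that order.

Every infinite dimensional standard group contains $\phi$, so $H(G)$ is a Lie group that contains $L$. Neither of $\Mob$ and $\Lin$ contains the other, and neither preserves area. Hence $H(G)=L$ in all four cases. So $G$ is nonstandard, and by Theorem A its bi-Lipschitz elements lie in $L$.

Finally, repeat the construction, each time adding the generators $f$ found so far to $\Phi$. This gives infinitely many distinct groups of each type. \qed

\section{Higher dimensions and intermediate regularity}\label{sec:beyond}

Theorem~\ref{thm:exotic} and the first paragraph of Section~\ref{sec:proofB} hold in every dimension $n\geq2$. Taking for $\Phi$ a single homeomorphism outside $L$ that is isotopic to the identity, we obtain the following.

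\begin{Corollary}
Let $n\geq2$. The orientation-preserving M\"obius group of $\bS^n$, and the group $\mathrm{PSL}(n+1,\R)$ acting on $\RP^n$, are not maximal closed subgroups of the identity components of the respective homeomorphism groups.
\end{Corollary}

Together with \cite{GM06}, this shows that the M\"obius group of $\bS^n$ is maximal if and only if $n=1$. Our construction breaks down on the circle because the points in Lemma~\ref{lem:move} cannot pass each other.

We do not classify the nonstandard groups. The compactness arguments of Section~\ref{sec:exotic} also give no explicit modulus of continuity for their generators. In particular, we do not know whether `bi-Lipschitz' can be replaced by `bi-H\"older' in Theorem A.

\end{document}
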